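\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}\newcommand{\EE}{\mathbb{E}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\bA}{\bm A}\newcommand{\bB}{\bm B}\newcommand{\bC}{\bm C}\newcommand{\bD}{\bm D}
\newcommand{\bG}{\bm G}\newcommand{\bH}{\bm H}\newcommand{\bI}{\bm I}\newcommand{\bJ}{\bm J}
\newcommand{\bK}{\bm K}\newcommand{\bL}{\bm L}\newcommand{\bM}{\bm M}\newcommand{\bN}{\bm N}
\newcommand{\bQ}{\bm Q}\newcommand{\bR}{\bm R}\newcommand{\bS}{\bm S}\newcommand{\bU}{\bm U}
\newcommand{\bV}{\bm V}\newcommand{\bW}{\bm W}\newcommand{\bX}{\bm X}\newcommand{\bY}{\bm Y}
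\newcommand{\bZ}{\bm Z}\newcommand{\be}{\bm e}\newcommand{\bh}{\bm h}\newcommand{\bi}{\bm i}
\newcommand{\bj}{\bm j}\newcommand{\bu}{\bm u}\newcommand{\bw}{\bm w}\newcommand{\bx}{\bm x}
\newcommand{\by}{\bm y}\newcommand{\hu}{\widehat{\bm u}}\newcommand{\hl}{\widehat{\lambda}}
\newcommand{\tB}{\widetilde{\bm B}}
\newcommand{\fX}{\mathfrak{X}}\newcommand{\fG}{\mathfrak{G}}\newcommand{\fL}{\mathfrak{L}}\newcommand{\fR}{\mathfrak{R}}
\newcommand{\sD}{\mathcal{D}}\newcommand{\sE}{\mathcal{E}}\newcommand{\sH}{\mathcal{H}}\newcommand{\sK}{\mathcal{K}}
\newcommand{\sN}{\mathcal{N}}\newcommand{\sR}{\mathcal{R}}\newcommand{\sV}{\mathcal{V}}
\newcommand{\Wass}{\mathsf{W}_2}\newcommand{\Cyc}{\mathsf{Cyc}}\newcommand{\Dih}{\mathsf{Dih}}
\newcommand{\id}{\mathsf{id}}\newcommand{\est}{\mathsf{est}}\newcommand{\Df}{\mathsf{D}f}
\newcommand{\wick}[1]{{:}#1{:}}\newcommand{\trunc}[1]{[\![#1]\!]}
\DeclareMathOperator{\Tr}{\mathsf{Tr}}\DeclareMathOperator{\Cov}{\mathsf{Cov}}
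\DeclareMathOperator{\Var}{\mathsf{Var}}\DeclareMathOperator{\spec}{\mathsf{spec}}
\DeclareMathOperator{\im}{\mathsf{Im}}

\title{Second-order intrinsic freeness and the fluctuations of spiked matrix models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The intrinsic freeness theory of Bandeira, Boedihardjo, and van Handel (2023) describes an arbitrary Gaussian matrix $\bX$ to leading order by an operator $\fX$ built from free semicircular variables. We show that $\fX$ also determines the fluctuations of $\bX$. For smooth $f$ and $\|\bB\|_F\le1$, the statistic $\Tr(\bB f(\bX))$ fluctuates on a scale of at most $v=\|\Cov(\bX)\|^{1/2}$. We prove that it is within Wasserstein distance $O(v^2)$ of a Gaussian variable whose variance we compute from $\fX$. Beyond a normalization, nothing is assumed about the mean or covariance of $\bX$. The constants are dimension-free, and the order $v^2$ is optimal.

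We then determine the joint fluctuations of the outlier eigenvalue and eigenvector in spiked models with arbitrary Gaussian noise. This settles two conjectures of Kunisky (2026), which predict the eigenvector covariance from the dual optimizer of Lehner's formula. Both fail, already for a two-block variance profile, because they omit a time-reversed term. With the correct covariance, the predicted Gaussian limit holds whenever $v=o(d^{-1/4})$, and this threshold is sharp. We also show that the dual optimizer does give the second moment matrix of the eigenvector in nuclear norm.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Gaussian series and their free models}

Fix $d\ge2$ and real symmetric $d\times d$ matrices $\bA_0,\dots,\bA_n$. For independent $g_i\sim\sN(0,1)$, set
\[
\bW:=\sum_{i=1}^ng_i\bA_i,\qquad \bX:=\bA_0+\bW,\qquad \fX:=\bA_0\otimes1+\sum_{i=1}^n\bA_i\otimes(\mathfrak l_i+\mathfrak l_i^*).
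\]
Every real symmetric matrix with jointly Gaussian entries has the law of some such $\bX$. The $\mathfrak l_i:\xi\mapsto\be_i\otimes\xi$ are the creation operators on the full Fock space over $\CC^n$. This space has an orthonormal basis consisting of the vacuum $\Omega$ and the tensors $\be_{i_1}\otimes\cdots\otimes\be_{i_k}$. The $\mathfrak l_i+\mathfrak l_i^*$ form a free semicircular family for the state $\tau=\langle\Omega,\cdot\,\Omega\rangle$. We identify a matrix $\bB$ with the operator $\bB\otimes1$, and define
\[
\Phi(\bS):=\sum_{i=1}^n\bA_i\bS\bA_i,\qquad v^2:=\Big\|\sum_{i=1}^n\mathsf{vec}(\bA_i)\mathsf{vec}(\bA_i)^\top\Big\|.
\]
\emph{Throughout, we normalize so that $\|\Phi(\bI)\|=\|\EE\bW^2\|\le1$.} The noise is \emph{isotropic} if $\Phi(\bI)=\bI$. For orientation, $v^2\asymp1/d$ for the Gaussian orthogonal ensemble (GOE), and $v^2\asymp1/b$ for a band matrix of bandwidth $b$.

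When $v$ is small, the spectrum of $\bX$ is close to that of $\fX$. This phenomenon, discovered in \cite{BBvH}, is called \emph{intrinsic freeness}. We will use the following two forms of it.

\begin{theorem}[{\cite[Corollary 2.3]{BCSvH}, \cite[Theorem 1.6]{BKNPW}}]\label{thm:first}
For any Hermitian $\bA_0$, we have $|\EE\lambda_{\max}(\bX)-\lambda_{\max}(\fX)|\le Cv^{1/2}(\log d)^{3/4}$. If the noise is isotropic, then $\EE\|\bW\|\le2+16(v^2\log d)^{1/2}+16(v^2\log d)^{1/3}$.
\end{theorem}

The edge of $\fX$ is given by Lehner's formula \cite{Leh} and by its dual \cite[Theorem 1.9]{Kun}:
\begin{equation}\label{eq:lehner}
\lambda_{\max}(\fX)=\inf_{\bZ\succ\bm0}\lambda_{\max}\big(\bA_0+\bZ^{-1}+\Phi(\bZ)\big)=\max_{\bS\succeq\bm0,\ \Tr\bS=1}\Big\{\langle\bA_0,\bS\rangle+2\|\bS^{1/2}\Phi(\bS)^{1/2}\|_*\Big\}.
\end{equation}
These results are laws of large numbers. This paper supplies the corresponding central limit theorem.

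\subsection{Fluctuations and spiked matrix models}

Fluctuation formulas have so far been derived one family of models at a time. For linear eigenvalue statistics, see \cite{AZ} for variance profiles, \cite{MS,DMB,KN} for block matrices, and \cite{EL} for mean-field correlated matrices. For matrix entries and general observables of Wigner matrices, see \cite{PRS,CES}. Several of these works allow non-Gaussian entries or fine spectral scales, which we do not consider. For arbitrary covariance, Chatterjee \cite{Cha} bounded the distance of linear statistics from Gaussianity, but his bound leaves the variance undetermined.

The problem is especially natural for the \emph{spiked model} $\bX_\theta:=\bX+\theta\bu\bu^\top$, where $\theta>0$ and $\bu$ is a real unit vector. Write $\hl$ for its largest eigenvalue and $\hu$ for a corresponding unit eigenvector with $\langle\hu,\bu\rangle\ge0$. Fluctuations of $\hu$ are known for Wigner noise \cite{CDM,CK} and for dense variance profiles with diverging spikes \cite{BCH}. Fluctuations of $\hl$ for inhomogeneous independent Gaussian entries are studied in \cite{GLZ}.

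For correlated noise, Kunisky proposed the following. Let $\bS^\star$ be a maximizer in \eqref{eq:lehner} for the mean $\bA_0+\theta\bu\bu^\top$.

\begin{conjecture}[{\cite[Conjectures 1.18 and 1.19]{Kun}}]\label{conj}
Let $\bA_0=\bm0$, fix $\theta>1$, and let the noise be isotropic with $v=o((\log d)^{-3/2})$. Suppose that $\bS^\star$ is unique. Let $\bR\in\RR^{r\times d}$ have $r$ fixed, $\|\bR\|=O(1)$, and $d\,\bR\bS^\star\bR^\top\to\bm\Gamma$. Then:
\begin{enumerate}
\item $d\,\bR\,\EE[\hu\hu^\top]\bR^\top\to\bm\Gamma$.
\item If $\bR\bu=\bm0$, then $\sqrt d\,\bR\hu$ converges in law to $\sN(\bm0,\bm\Gamma)$.
\end{enumerate}
The same holds with $\bS^\star$ replaced by the dual certificate $\bS^{\est}$ recalled in Section~\ref{sec:counter}.
\end{conjecture}

That paper also leaves open the fluctuations of $\hu$ in the direction of $\bu$, and the question of a metric in which $\EE[\hu\hu^\top]$ is close to $\bS^\star$. We address all of these questions.

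\subsection{Main results}

\subsubsection{A central limit theorem for all Gaussian matrices}

We study the statistics $F=\Tr(\bB f(\bX))$, with $\bB$ real symmetric and $f$ smooth. The choice $\bB=\bI/\sqrt d$ gives linear eigenvalue statistics, and $\bB=\frac12(\bx\by^\top+\by\bx^\top)$ gives $\langle\bx,f(\bX)\by\rangle$. With $\Df(\bX)[\bB]:=\frac{d}{dt}f(\bX+t\bB)|_{t=0}$, we have $\partial F/\partial g_i=\Tr(\bA_i\Df(\bX)[\bB])$. Our covariance is obtained by substituting $\fX$ for $\bX$ in this gradient.

\begin{definition}[Free covariance]\label{def:V}
For $k\ge1$, let $c_F^{(k)}(i_1,\dots,i_k)$ be the coefficient of $\be_{i_2}\otimes\cdots\otimes\be_{i_k}$ (of $\Omega$ if $k=1$) in the vector $(\Tr\otimes\id)\big(\bA_{i_1}\Df(\fX)[\bB]\big)\Omega$. Set $w_1=w_2=1$ and $w_k=2$ for $k\ge3$, and define
\[
\sV(F,F'):=\sum_{k\ge1}\frac{w_k}{k}\sum_{\bi\in[n]^k}c_F^{(k)}(\bi)\,c_{F'}^{(k)}(\bi).
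\]
\end{definition}

This is a positive semidefinite form on real statistics, and it depends only on the values of $f$ near $\spec(\fX)$. To interpret it, recall that $\Var F=\sum_k\frac1k\sum_i\|J_{k-1}\partial_iF\|_{L^2}^2$, where $J_k$ is the projection to the $k$th Wiener chaos. Thus $\sV$ replaces the Gaussians by semicirculars in this exact formula, and doubles every term of order at least three.

Write $\Wass$ for the quadratic Wasserstein distance and $\|f\|_{(s)}:=\sum_{l=0}^s\|f^{(l)}\|_{L^1(\RR)}$.

\begin{theorem}[Second-order intrinsic freeness]\label{thm:main}
There are absolute constants $s$ and $C$ such that the following holds for all $d$, $n$, and $\bA_0,\dots,\bA_n$ as above. For $j\in[r]$, let $F_j=\Tr(\bB_jf_j(\bX))$, where $\|\bB_j\|_F\le1$ and $f_j\in C_c^\infty(\RR)$ is real with $\|f_j\|_{(s)}\le1$. Then:
\begin{enumerate}
\item $|\Cov(F_j,F_l)-\sV(F_j,F_l)|\le Cv^4$.
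\item $\Wass\big((F_j-\EE F_j)_{j},\ \sN(\bm0,[\sV(F_j,F_l)]_{j,l})\big)\le Cr^{3/2}v^2$.
\item $\|\EE f_j(\bX)-(\id\otimes\tau)f_j(\fX)\|\le Cv^2$.
\end{enumerate}
\end{theorem}

Part 3 is known from \cite{BBvH}; we include it because it gives the centering when $\bB_j$ has low rank. The standard deviations here are $O(v)$. Part 2 gives a central limit theorem for every statistic whose standard deviation is much larger than $v^2$, however slowly $v\to0$ compared with $d$. Hermitian Gaussian matrices are covered as well: their real $2d\times2d$ representation preserves the normalization and multiplies $v$ by $\sqrt2$.

For resolvents, $\sV$ has a closed form. Write $\bG(z):=(z-\bX)^{-1}$ and $\bM(z):=(\id\otimes\tau)(z-\fX)^{-1}$, and let $\bM(z;\bB)$ denote the latter with $\bA_0$ replaced by $\bA_0+\bB$.

\begin{proposition}[Determinantal formula]\label{prop:det}
For $z,z'\notin\RR$, let $\sK=\sK_{t,t'}$ be the linear map on $\CC^{d\times d}$ given by $\sK(\bS):=\bM(z;t\bB)\,\Phi(\bS)\,\bM(z';t'\bB')$. Then
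\[
\sV\big(\Tr(\bB\bG(z)),\Tr(\bB'\bG(z'))\big)=-\frac{\partial^2}{\partial t\,\partial t'}\Big[2\log\det(1-\sK)+\Tr\sK+\frac12\Tr\sK^2\Big]_{t=t'=0}.
\]
\end{proposition}

The map $\sK$ is a two-point version of the map $\bS\mapsto\bZ\Phi(\bS)\bZ$ that expresses complementary slackness in \eqref{eq:lehner}.

\subsubsection{Outlier eigenvalues and eigenvectors}

For $\bx\in\RR^d$, write $m_{\bx}(z):=\langle\bx,\bM(z)\bu\rangle$.

\begin{theorem}[General outliers]\label{thm:outlier}
Let $0<\delta\le1$, and suppose that $\theta,\|\bA_0\|,\EE\|\bW\|\le1/\delta$. Suppose that $\theta m_{\bu}(\lambda)=1$ for some $\lambda\ge\max\{\lambda_{\max}(\fX),\EE\lambda_{\max}(\bX)\}+\delta$, and put $a:=-m_{\bu}'(\lambda)$. Let $\gamma_{\bx}$ and $\dot\gamma$ be centered jointly Gaussian variables with the covariances that $\sV$ assigns to $\langle\bx,\bG(\lambda)\bu\rangle$ and $\langle\bu,\bG'(\lambda)\bu\rangle$. Define
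\begin{equation}\label{eq:xi}
\xi_{\bx}:=\frac1{\sqrt a}\left[m_{\bx}(\lambda)+\gamma_{\bx}+\frac{m_{\bx}'(\lambda)}a\gamma_{\bu}+\frac{m_{\bx}(\lambda)}{2a}\Big(\dot\gamma+\frac{m_{\bu}''(\lambda)}a\gamma_{\bu}\Big)\right].
\end{equation}
Then, for all unit vectors $\bx_1,\dots,\bx_r$,
\[
\Wass\Big(\big(\hl,\langle\bx_1,\hu\rangle,\dots,\langle\bx_r,\hu\rangle\big),\ \big(\lambda+\gamma_{\bu}/a,\xi_{\bx_1},\dots,\xi_{\bx_r}\big)\Big)\le C(\delta,r)\,v^2.
\]
\end{theorem}

By Theorem~\ref{thm:first}, the conditions on the two expectations follow from the corresponding conditions on $\fX$, after decreasing $\delta$, once $v(\log d)^{3/2}$ is small.

For isotropic noise, the answer is fully explicit. For $\bi\in[n]^k$, write $\bA_{\bi}:=\bA_{i_1}\cdots\bA_{i_k}$. Define
\begin{equation}\label{eq:Gamma}
\bm\Gamma_1:=\Phi(\bu\bu^\top),\qquad \bm\Gamma_k:=\sum_{\bi\in[n]^k}\bA_{\bi}\bu\bu^\top\bA_{\bi}^\top+\sum_{\bi\in[n]^k}\bA_{\bi}\bu\bu^\top\bA_{\bi}\quad(k\ge2).
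\end{equation}
The first sum is $\Phi^k(\bu\bu^\top)$. The second, which we call the \emph{time-reversed term}, pairs each word with its reversal; it is the analog of the ``cooperon'' in the physics of disordered systems. The matrices $\bm\Gamma_k$ are positive semidefinite.

\begin{theorem}[Isotropic outliers]\label{thm:iso}
For each $\theta>1$ there is $c(\theta)>0$ such that the following holds when $\bA_0=\bm0$, the noise is isotropic, and $v^2\log d\le c(\theta)$. Let $\bh_k\sim\sN(\bm0,\bm\Gamma_k)$ be independent, let $\bQ:=\bI-\bu\bu^\top$, and set
\begin{align*}
\lambda^{\mathsf G}&:=\theta+\theta^{-1}+(\theta-\theta^{-1})\sum_{k\ge1}\theta^{-k}\langle\bu,\bh_k\rangle,\\
\bu^{\mathsf G}&:=\sqrt{1-\theta^{-2}}\left(\bu+\sum_{k\ge1}\theta^{-k}\Big[\bQ\bh_k+\Big(\frac{\theta^2}{\theta^2-1}-\frac{k+1}2\Big)\langle\bu,\bh_k\rangle\bu\Big]\right).
\end{align*}
Then $\Wass\big((\hl,\bR\hu),(\lambda^{\mathsf G},\bR\bu^{\mathsf G})\big)\le C(\theta,r)\,v^2$ for every $\bR\in\RR^{r\times d}$ with $\|\bR\|\le1$.
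\end{theorem}

In particular, if $v=o(d^{-1/4})$, then both statements of Conjecture~\ref{conj} hold for $\bR\bu=\bm0$ once $\bS^\star$ is replaced by
\begin{equation}\label{eq:Sigma}
\bm\Sigma:=(1-\theta^{-2})\sum_{k\ge1}\theta^{-2k}\bm\Gamma_k.
\end{equation}
The condition on $v$ cannot be relaxed.

\begin{theorem}[Sharpness]\label{thm:sharp}
Fix $\theta>1$ and $\bA_0=\bm0$. There are isotropic noise models with $v\asymp d^{-1/4}$ and unit vectors $\bx\perp\bu$ such that $\sqrt d\,\langle\bx,\hu\rangle$ converges in law to $\xi_1\xi_2/(2\theta\sqrt{\theta^2-1})$, for independent standard Gaussians $\xi_1,\xi_2$. The order $v^2$ is optimal in Part 2 of Theorem~\ref{thm:main} and in Theorems~\ref{thm:outlier} and~\ref{thm:iso}.
\end{theorem}

\subsubsection{The dual optimizer of Lehner's formula}

The replacement of $\bS^\star$ by $\bm\Sigma$ is necessary even for dense noise with independent entries.

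\begin{theorem}[Conjecture~\ref{conj} is false]\label{thm:counter}
Fix $\theta>1$ and $\kappa\in(0,1)$, and put $y:=\theta^{-2}$. For even $d\ge4$, let $\bm\epsilon\in\{\pm1\}^d$ have sum zero. Let $\bA_0=\bm0$, and let $\bW$ have independent entries up to symmetry, with
\[
\EE W_{ab}^2=(1+\delta_{ab})\frac{1+\kappa\epsilon_a\epsilon_b}{d+1+\kappa}.
\]
Let $\bu=(1,\dots,1)/\sqrt d$ and $\bx=\bm\epsilon/\sqrt d$. The noise is isotropic, $v^2\le4/d$, and $\bS^\star$ and $\bS^{\est}$ are unique. For either of these two matrices $\bS$,
\[
d\,\bx^\top\bS\bx\to y+\kappa y(1-y).
\]
However, $\sqrt d\,\langle\bx,\hu\rangle$ converges in $\Wass$ to a centered Gaussian of the strictly larger variance
\[
y+\frac{\kappa y(1-y)}{1-\kappa y}.
\]
\end{theorem}

For example, with $\theta=\sqrt2$ and $\kappa=1/2$, the predicted variance is $5/8$ and the true one is $2/3$. (The sequence can be completed at odd $d$ with GOE noise and rescaled test vectors.)

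We will see that the time-reversed term has nuclear norm at most $v^2$, while $\Phi^k(\bu\bu^\top)$ has trace one. It can therefore matter at leading order in only a few directions, which is consistent with the numerical agreement reported in \cite{Kun}. Indeed, in nuclear norm the heuristic behind the conjecture is correct.

\begin{proposition}\label{prop:nuclear}
In the setting of Theorem~\ref{thm:outlier}, every dual optimizer satisfies
\[
\|\EE[\hu\hu^\top]-\bS^\star\|_*\le C(\delta)\,v^{1/4}(\log d)^{3/8}.
\]
\end{proposition}

\begin{remark}[Ideas and their sources]
We compare $\bX$ and $\fX$ through creation and annihilation operators, following \cite{BKNPW}, where Lemma~\ref{lem:cross} is used to bound norms. We use this comparison to expand the resolvent in Wiener chaos. The covariance of two chaoses of order $k$ is a sum over $k!$ matchings between two cycles. For classical ensembles, the genus expansion shows that the planar matchings dominate \cite{MS}. No such expansion is available here, and our main step, Lemma~\ref{lem:ring}, replaces it by a norm inequality valid for all covariances. Gaussianity itself comes from a second-order Poincar\'e inequality in the spirit of \cite{Cha}, proved by a martingale embedding as in \cite{EMZ}.
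\end{remark}

\section{Preliminaries}

\subsection{Notation}

We write $\|\cdot\|$, $\|\cdot\|_F$, and $\|\cdot\|_*$ for the operator, Frobenius, and nuclear norms, and $\|\bY\|_{L^2}^2:=\EE\|\bY\|_F^2$ for random matrices. Constants $C$ may change from line to line.

For $t,t':[n]^k\to\CC$ and $\pi\in S_k$, put $(t,t'):=\sum_{\bi}t(\bi)t'(\bi)$ and $t^\pi(\bi):=t(i_{\pi(1)},\dots,i_{\pi(k)})$. Let $\Cyc_k\subseteq\Dih_k\subseteq S_k$ be the group of cyclic shifts and the group generated by these and the reversal. Note that $|\Dih_k|=kw_k$. Hence, if $t$ is invariant under reversal,
\begin{equation}\label{eq:dih}
\frac{w_k}k\Big(\sum_{\pi\in\Cyc_k}t^\pi,\sum_{\pi\in\Cyc_k}t'^{\,\pi}\Big)=w_k\sum_{\pi\in\Cyc_k}(t^\pi,t')=\sum_{\pi\in\Dih_k}(t^\pi,t').
\end{equation}

\subsection{Linear algebra}

The definition of $v$ and our normalization give, for complex vectors and matrices,
\begin{gather}
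\Big\|\sum_ih_i\bA_i\Big\|_F\le v\|\bh\|,\qquad\sum_i|\Tr(\bA_i\bY)|^2\le v^2\|\bY\|_F^2,\label{eq:v}\\
\sum_i\|\bA_i\bY\|_F^2\le\|\bY\|_F^2,\qquad\Big\|\sum_i\bA_i\bY_i\Big\|_F^2\le\sum_i\|\bY_i\|_F^2.\label{eq:sigma}
\end{gather}
The bounds \eqref{eq:sigma} also hold for right multiplication. In particular, $\Phi$ contracts the Frobenius norm.

\begin{lemma}[Crossing inequality, {\cite[Proposition 1.3 and Lemma 4.7]{BKNPW}}]\label{lem:cross}
Let $\sH$ be a Hilbert space, $f_i,h_i\in\CC^d\otimes\sH$, and $\bN\in\CC^{d\times d}$. Then
\[
\Big|\sum_{i,j}\langle\bA_jf_i,\bN\bA_ih_j\rangle\Big|\le v^2\|\bN\|\Big(\sum_i\|f_i\|^2\Big)^{1/2}\Big(\sum_j\|h_j\|^2\Big)^{1/2}.
\]
Equivalently, $\sum_i\|\sum_j\bA_j\bN\bA_ih_j\|^2\le v^4\|\bN\|^2\sum_j\|h_j\|^2$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, we may take $\sH=\CC$. Put $\bU_c=\sum_i\overline{(f_i)_c}\bA_i$ and $\bH_b=\sum_j(h_j)_b\bA_j$. The sum equals $\sum_{b,c}\be_c^\top\bH_b\bN\bU_c\be_b$. Its modulus is at most $\|\bN\|(\sum_b\|\bH_b\|_F^2)^{1/2}(\sum_c\|\bU_c\|_F^2)^{1/2}$, and \eqref{eq:v} finishes the proof.
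\end{proof}

\subsection{Resolvents}

By the Helffer--Sj\"ostrand formula \cite{Dav}, for $f\in C_c^\infty(\RR)$ and $s\ge2$ there is a complex measure $\mu_f$ on $\{0<|\im z|\le1\}$ with
\begin{equation}\label{eq:HS}
f(t)=\int\frac{d\mu_f(z)}{z-t}\quad(t\in\RR),\qquad\int|\im z|^{-(s-1)}\,d|\mu_f|(z)\le C_s\|f\|_{(s)}.
\end{equation}

Let $|\im z|\ge\eta$ with $0<\eta\le1$, and write $\fG=(z-\fX)^{-1}$ and $\bM=\bM(z)$. Then $\|\bM\|\le\eta^{-1}$. Also $\bM^\top=\bM$, because the matrices $(\id\otimes\tau)\fX^k$ are real symmetric. The matrix Dyson equation \cite{HT} reads
\begin{equation}\label{eq:dyson}
\bM^{-1}=z-\bA_0-\Phi(\bM).
\end{equation}

We need two consequences. First, let $\bK:=(\id\otimes\tau)(\fG^*\fG)=(\bM-\bM^*)/(\bar z-z)$ and $\bN:=\bI+\Phi(\bK)$. Subtracting \eqref{eq:dyson} from its adjoint gives $\bK=\bM^*\bN\bM$. Therefore
\begin{equation}\label{eq:lyap}
\Phi(\bM^*\bN\bM)=\bN-\bI,\qquad\|\bM^*\bN\bM\|\le\eta^{-2},\qquad\bI\preceq\bN\preceq2\eta^{-2}\bI.
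\end{equation}
Second, for real symmetric $\bB$ with $\|\bB\|_F\le1$, let $\tB:=\frac d{dt}\bM(z;t\bB)|_{t=0}=(\id\otimes\tau)(\fG\bB\fG)$. This matrix is symmetric. Since $\Tr\otimes\tau$ is a trace, $\fG\bB\fG$ has norm at most $\eta^{-2}$ in $L^2(\Tr\otimes\tau)$, so $\|\tB\|_F\le\eta^{-2}$. Differentiating \eqref{eq:dyson} gives
\begin{equation}\label{eq:D}
\tB=\bM\bD\bM,\qquad\text{where }\bD:=\bB+\Phi(\tB).
\end{equation}

\subsection{Wick ordering}

We recall some standard facts \cite{Jan}. For a polynomial $P$ in $\zeta_1,\dots,\zeta_n$ with coefficients in a Hilbert space, put $\|P\|_2^2:=\EE\|P(\zeta)\|^2$, where the $\zeta_i$ are independent standard complex Gaussians. Let $\wick P$ be the function of $g$ obtained by replacing each $\zeta_i^l$ by the monic Hermite polynomial of degree $l$ in $g_i$. Then $P\mapsto\wick P$ is an isometry into $L^2$, and
\[
\EE\,\wick P=P(0),\qquad\partial_i\wick P=\wick{\partial_iP},\qquad g_i\,\wick P=\wick{(\zeta_i+\partial_i)P}.
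\]
Homogeneous polynomials of different degrees are orthogonal, and multiplication by $\zeta_i$ is adjoint to $\partial_i$. For $P$ and $P_1,\dots,P_n$ homogeneous of degree $k$,
\begin{equation}\label{eq:number}
\sum_i\|\partial_iP\|_2^2=k\|P\|_2^2,\qquad\Big\|\sum_i\zeta_iP_i\Big\|_2^2\le(k+1)\sum_i\|P_i\|_2^2.
\end{equation}

On polynomials with values in $\CC^d\otimes\sH$, define $\bL:=\sum_i\zeta_i\bA_i$ and its adjoint $\sD:=\sum_i\bA_i\partial_i$. Then $\bW\wick P=\wick{(\bL+\sD)P}$. For any matrix $\bY$, the product rule gives
\begin{equation}\label{eq:comm}
\sD(\bY\bL P)=\Phi(\bY)P+\sE_{\bY}P,\qquad\sE_{\bY}:=\sum_{i,j}\zeta_j\bA_i\bY\bA_j\partial_i.
\end{equation}
The operator $\sE_{\bY}$ preserves degree. By Lemma~\ref{lem:cross} and \eqref{eq:number}, its norm in degree $k$ is at most $kv^2\|\bY\|$.

\section{Chaos expansion of the resolvent}\label{sec:chaos}

In this section and in Section~\ref{sec:ring}, we fix $0<\eta\le1$, $|\im z|\ge\eta$, and $\|\bB\|_F\le1$. We write $a\lesssim b$ for $a\le C\eta^{-C}b$ with $C$ absolute, and set
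\[
p:=\lfloor\eta^2/(2v^2)\rfloor,\qquad\rho:=(1-\eta^2/4)^{1/2}.
\]
For each fixed $C$, we have $\sum_{k\ge1}k^C\rho^k\lesssim1$ and $\sum_{k\ge p}(k+1)^C\rho^k\lesssim v^4$. The second bound holds because $\rho^{p/2}\le Ce^{-\eta^4/(32v^2)}\lesssim v^4$. The statistic under study is $F:=\Tr(\bB\bG)$, where $\bG=\bG(z)$.

\subsection{Decay of words}

A \emph{letter} is one of the following two maps on polynomials with values in $\CC^d\otimes\sH$. The \emph{Gaussian letter} is $P\mapsto\bL P$. The \emph{free letter} is $P\mapsto\sum_i(\bA_iP)\otimes\be_i$, which adds a new tensor factor $\CC^n$ to $\sH$.

\begin{lemma}\label{lem:decay}
Let $P$ be homogeneous and let $\bC_1,\dots,\bC_k$ be letters. If each Gaussian letter below acts on a polynomial of degree at most $p$, then
\[
\|\bM\bC_k\cdots\bM\bC_1P\|_2\le\sqrt2\,\eta^{-1}\rho^k\|P\|_2.
\]
For matrix-valued $P$, the same bound holds for $P\bC_1\bM\cdots\bC_k\bM$.
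\end{lemma}

\begin{proof}
Let $\|P\|_{\bN}^2:=\langle P,\bN P\rangle$, with $\bN$ from \eqref{eq:lyap}. For the free letter, \eqref{eq:lyap} gives $\|\bM\bC P\|_{\bN}^2=\|P\|_{\bN}^2-\|P\|_2^2$. For the Gaussian letter, \eqref{eq:comm} gives the same expression plus a term of size at most $pv^2\eta^{-2}\|P\|_2^2\le\frac12\|P\|_2^2$. In both cases,
\[
\|\bM\bC P\|_{\bN}^2\le\|P\|_{\bN}^2-\tfrac12\|P\|_2^2\le\rho^2\|P\|_{\bN}^2.
\]
Iterate, and compare the two norms using \eqref{eq:lyap}. The last claim follows by transposition.
\end{proof}

\subsection{The free expansion}

Define the tensors
\begin{equation}\label{eq:t}
t_k(\bi):=\Tr(\tB\bA_{i_1}\bM\bA_{i_2}\cdots\bM\bA_{i_k}).
\end{equation}
They are invariant under reversal, because all of the factors are symmetric.

\begin{proposition}\label{prop:free}
We have $c_F^{(k)}=\sum_{\pi\in\Cyc_k}t_k^\pi$ and $\|c_F^{(k)}\|\lesssim vk\rho^k$.
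\end{proposition}

\begin{proof}
Let $\fL:=\sum_i\bA_i\otimes\mathfrak l_i$, so that $\fL^*\bY\fL=\Phi(\bY)$ for every matrix $\bY$. The series $\fR:=\sum_{k\ge0}(\bM\fL)^k\bM$ converges in norm by Lemma~\ref{lem:decay}, and $\fR=\bM+\bM\fL\fR$. By \eqref{eq:dyson},
\[
(z-\fX)\fR=(\bM^{-1}-\fL)\fR+\Phi(\bM)\fR-\fL^*\fR=1-\fL^*\bM.
\]
The operator $\fL^*$ vanishes on $\CC^d\otimes\Omega$. On this subspace we therefore have $\fR=\fG$, and, by \eqref{eq:D},
\[
\fR\bD\fR=\fG\big(\bD\fR-\fL^*\bM\bD\bM\fL\fR\big)=\fG\big(\bD-\Phi(\tB)\big)\fR=\fG\bB\fG.
\]
Now $\fG\bB\fG=\Df(\fX)[\bB]$ for $f(t)=(z-t)^{-1}$. The part of $\fR\bD\fR$ of degree $k-1$ is $\sum_{a+b=k-1}(\bM\fL)^a\tB(\fL\bM)^b$. Taking the trace against $\bA_{i_1}$, its $k$ terms give the $k$ cyclic shifts of $t_k$. The norm bound follows from Lemma~\ref{lem:decay} and \eqref{eq:v}.
\end{proof}

\subsection{The Gaussian expansion}

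We now repeat this calculation for $\bX$, keeping track of the crossings. Let
\[
T_k:=\sum_{\bi\in[n]^k}t_k(\bi)\zeta_{i_1}\cdots\zeta_{i_k}=\Tr\big(\tB\bL(\bM\bL)^{k-1}\big).
\]

\begin{proposition}\label{prop:gauss}
We have $\|\EE\bG-\bM\|\lesssim v^2$ and $\big\|F-\EE F-\sum_{k=1}^{p+1}\wick{T_k}\big\|_{L^2}\lesssim v^3$.
\end{proposition}

\begin{proof}
Consider formal power series $P=\sum_kP_k$ in $\zeta$ with matrix coefficients, where $P_k$ is homogeneous of degree $k$. Say that $P$ has \emph{size} $\varepsilon$ if $\|P_k\|_2\lesssim\varepsilon(k+1)^C\rho^k$ for all $k\le p+1$. In that case $\trunc P:=\sum_{k\le p}\wick{P_k}$ has $\|\trunc P\|_{L^2}\lesssim\varepsilon$.

Let $\sR:=\sum_{k\ge0}(\bM\bL)^k\bM$. This series is symmetric and satisfies
\[
\sR=\bM+\bM\bL\sR=\bM+\sR\bL\bM,\qquad\partial_i\sR=\sR\bA_i\sR.
\]
If $P$ has size $\varepsilon$, then so do $\sR P$ and $P\sR$ by Lemma~\ref{lem:decay}, while $\sE_{\bM}P$ has size $v^2\varepsilon$.

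\emph{Step 1: an approximate inverse.} Let $Q$ have size $1$, and put $P=\sR Q=\bM Q+\bM\bL P$. By \eqref{eq:dyson} and \eqref{eq:comm},
\[
(z-\bA_0-\bL-\sD)P=Q-\sD(\bM Q)-\sE_{\bM}P.
\]
Truncating at degree $p$ gives
\[
(z-\bX)\trunc P=\trunc{Q-\sD(\bM Q)}-\trunc{\sE_{\bM}P}-\wick{\bL P_p}+\wick{\sD P_{p+1}}.
\]
By \eqref{eq:comm} with $\bY=\bI$, the map $\bL$ has norm at most $\sqrt{1+pv^2}\le\sqrt2$ in degree $p$. So does its adjoint $\sD$ in degree $p+1$. The last three terms are therefore $\lesssim v^2$ in $L^2$. Since $\|\bG\|\le\eta^{-1}$,
\begin{equation}\label{eq:inverse}
\big\|\bG\trunc{Q-\sD(\bM Q)}-\trunc{\sR Q}\big\|_{L^2}\lesssim v^2.
\end{equation}
In particular, $\|\bG\bY-\trunc{\sR\bY}\|_{L^2}\lesssim v^2$ for every constant $\bY$ with $\|\bY\|_F\le1$. Taking expectations proves the first claim. Taking $\bY=\bB$ and transposing gives
\begin{equation}\label{eq:BG}
\|\bB\bG-\trunc{\bB\sR}\|_{L^2}\lesssim v^2.
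\end{equation}

\emph{Step 2: two resolvents.} Now take $Q=\bD\sR$, and let $P:=\bM\bD\sR=\tB+P\bL\bM$. Both have size $1$. We have $\sD(\bM Q)=\sum_i\bA_i\bM\bD\sR\bA_i\sR=\Phi(P)\sR$, and so, by \eqref{eq:D},
\[
Q-\sD(\bM Q)=\bB\sR-\Phi(P\bL\bM)\sR.
\]
For any matrix $\bY$, we have $\Phi(\bY\bA_j\bM)^\top=\sum_i\bA_i\bM\bA_j(\bY^\top\bA_i)$. Lemma~\ref{lem:cross} and \eqref{eq:sigma} then give
\[
\sum_j\|\Phi(\bY\bA_j\bM)\|_F^2\le v^4\eta^{-2}\|\bY\|_F^2.
\]
By \eqref{eq:number}, the series $\Phi(P\bL\bM)=\sum_j\zeta_j\Phi(P\bA_j\bM)$ has size $v^2$, and hence so does $\Phi(P\bL\bM)\sR$. Combining \eqref{eq:inverse} and \eqref{eq:BG},
\begin{equation}\label{eq:GBG}
\|\bG\bB\bG-\trunc{\sR\bD\sR}\|_{L^2}\lesssim v^2.
\end{equation}

\emph{Step 3: integrating the gradient.} We have $\partial_iF=\Tr(\bA_i\bG\bB\bG)$ and $\partial_iT_k=\Tr(\bA_i(\sR\bD\sR)_{k-1})$. By \eqref{eq:v} and \eqref{eq:GBG}, the gradient of $F-\sum_{k=1}^{p+1}\wick{T_k}$ has $L^2$ norm $\lesssim v^3$. The Gaussian Poincar\'e inequality completes the proof.
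\end{proof}

\section{Central limit theorem}

\subsection{Only dihedral matchings contribute}\label{sec:ring}

Take a second pair $(z',\bB')$ with $|\im z'|\ge\eta$ and $\|\bB'\|_F\le1$, and mark the associated objects by primes. Wick's formula gives
\begin{equation}\label{eq:wick}
\EE[\wick{T_k}\,\wick{T_k'}]=\EE[T_k(\zeta)T_k'(\bar\zeta)]=\sum_{\pi\in S_k}(t_k^\pi,t_k').
\end{equation}
We will show that the non-dihedral permutations contribute $\lesssim v^4$ in total. The gain comes from the following inequality, which involves just four matched pairs.

\begin{lemma}\label{lem:four}
For any matrices $\bU_{\alpha\beta}$ and $\bU'_\nu$, with all Greek indices ranging over $[n]$,
\begin{multline*}
\Big|\sum_{\alpha,\beta,\gamma,\nu}\Tr(\bU_{\alpha\beta}\bA_\gamma\bM\bA_\nu)\Tr(\bU'_\nu\bA_\alpha\bM'\bA_\gamma\bM'\bA_\beta)\Big|\\
\le\frac{v^4}{\eta^3}\Big(\sum_{\alpha,\beta}\|\bU_{\alpha\beta}\|_F^2\Big)^{1/2}\Big(\sum_\nu\|\bU'_\nu\|_F^2\Big)^{1/2}.
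\end{multline*}
\end{lemma}

\begin{proof}
For scalars $u_{\alpha\beta}$ and $a,b\in[d]$, let $\bY_{ab}:=\sum_{\alpha,\beta}u_{\alpha\beta}\bA_\beta\be_b\be_a^\top\bA_\alpha$. Then
\[
\sum_{\alpha,\beta}u_{\alpha\beta}(\bA_\alpha\bM'\bA_\gamma\bM'\bA_\beta)_{ab}=\Tr(\bA_\gamma\bM'\bY_{ab}\bM').
\]
Moreover, applying \eqref{eq:v} in each tensor factor,
\[
\sum_{a,b}\|\bY_{ab}\|_F^2=\Big\|\sum_{\alpha,\beta}u_{\alpha\beta}\bA_\alpha\otimes\bA_\beta\Big\|_F^2\le v^4\sum_{\alpha,\beta}|u_{\alpha\beta}|^2.
\]
Define $\bV_{ab\gamma}:=\sum_{\alpha,\beta}(\bA_\alpha\bM'\bA_\gamma\bM'\bA_\beta)_{ab}\,\bU_{\alpha\beta}$ and $\bV_{ab}:=\sum_\gamma\bV_{ab\gamma}\bA_\gamma$. We use \eqref{eq:sigma}, and then the two displays above and \eqref{eq:v} for each entry of the $\bU_{\alpha\beta}$, to get
\[
\sum_{a,b}\|\bV_{ab}\|_F^2\le\sum_{a,b,\gamma}\|\bV_{ab\gamma}\|_F^2\le v^6\eta^{-4}\sum_{\alpha,\beta}\|\bU_{\alpha\beta}\|_F^2.
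\]
The sum in the statement equals $\sum_{a,b,\nu}(\bU'_\nu)_{ba}\Tr(\bV_{ab}\bM\bA_\nu)$. Cauchy--Schwarz and one more use of \eqref{eq:v} give the result.
\end{proof}

\begin{lemma}\label{lem:ring}
For $k\le p+1$, we have $\big|\sum_{\pi\in S_k\setminus\Dih_k}(t_k^\pi,t_k')\big|\lesssim v^4k^5\rho^{2k}$.
\end{lemma}

\begin{proof}
We first partition the non-dihedral permutations into few classes. Call $j\in[k-1]$ a \emph{break} of $\pi$ if $\pi(j)-\pi(j+1)\not\equiv\pm1\pmod k$. The permutations with no break are exactly the dihedral ones.

For $\pi\notin\Dih_k$, let $j$ be the first break. The values $\pi(j)$ and $\pi(j+1)$ cannot both lie in $\{1,k\}$. Let $m$ be the first of the two that does not, and let $m'$ be the other. Since $j$ is a break, $m'\notin\{m-1,m,m+1\}$. Set
\[
J:=\{1,\dots,j+1\}\cup\{\pi^{-1}(m-1),\pi^{-1}(m+1)\}.
\]
Any permutation that agrees with $\pi$ on $J$ is non-dihedral and has the same $j$, $m$, $m'$, and $J$. Thus $S_k\setminus\Dih_k$ is partitioned into classes, each consisting of \emph{all} extensions of a partial bijection $\pi|_J$. The values $\pi(1),\dots,\pi(j)$ run consecutively around the cycle. A class is therefore determined by $j$, $\pi(1)$, a direction, $\pi(j+1)$, and the two preimages above, so there are at most $2k^5$ classes.

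Fix a class, and introduce an index $i_l\in[n]$ for each $l\in\pi(J)$. Put
\[
\bC_l:=\begin{cases}\bA_{i_{\pi(l)}}&l\in J,\\ \bL(\zeta)&l\notin J,\end{cases}\qquad
\bC'_l:=\begin{cases}\bA_{i_l}&l\in\pi(J),\\ \bL(\bar\zeta)&l\notin\pi(J).\end{cases}
\]
Wick's formula for complex Gaussians sums over all bijections between the remaining positions. So the sum of $(t_k^\pi,t_k')$ over the class equals
\begin{equation}\label{eq:class}
\sum_{(i_l)}\EE\big[\Tr(\bU\bC_j\bM\bC_{j+1})\Tr(\bU'\bC'_{m-1}\bM'\bC'_m\bM'\bC'_{m+1})\big],
\end{equation}
where
\begin{align*}
\bU&:=(\bM\bC_{j+2})\cdots(\bM\bC_k)\,\tB\,(\bC_1\bM)\cdots(\bC_{j-1}\bM),\\
\bU'&:=(\bM'\bC'_{m+2})\cdots(\bM'\bC'_k)\,\tB'\,(\bC'_1\bM')\cdots(\bC'_{m-2}\bM').
\end{align*}

Write $(\alpha,\gamma,\beta,\nu)=(i_{m-1},i_m,i_{m+1},i_{m'})$, and let $\bj$ collect the other indices. Then $\bU$ depends only on the indices $(\alpha,\beta,\bj)$, and $\bU'$ only on $(\nu,\bj)$. After transposing $\bU$ if $m=\pi(j+1)$, the summand in \eqref{eq:class} is that of Lemma~\ref{lem:four}. Regarding the indexed factors as free letters, Lemma~\ref{lem:decay} gives
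\[
\sum_{\alpha,\beta,\bj}\EE\|\bU\|_F^2\lesssim\rho^{2k},\qquad\sum_{\nu,\bj}\EE\|\bU'\|_F^2\lesssim\rho^{2k}.
\]
Apply Lemma~\ref{lem:four} for each $(\zeta,\bj)$, and then Cauchy--Schwarz in $(\zeta,\bj)$. This bounds the modulus of \eqref{eq:class} by $\lesssim v^4\rho^{2k}$.
\end{proof}

\begin{proposition}\label{prop:cov}
For $F=\Tr(\bB\bG(z))$ and $F'=\Tr(\bB'\bG(z'))$, we have $|\Cov(F,F')-\sV(F,F')|\lesssim v^4$, where $\Cov$ is extended bilinearly to complex variables.
\end{proposition}

\begin{proof}
The Poincar\'e inequality and \eqref{eq:v} give $\|F-\EE F\|_{L^2}\le v\eta^{-2}$, and likewise for $F'$. If $v\ge1$, the claim follows from this and the bound in Proposition~\ref{prop:free}. Otherwise, Proposition~\ref{prop:gauss} shows that $\Cov(F,F')$ differs by $\lesssim v^4$ from the sum of \eqref{eq:wick} over $k\le p+1$. By Lemma~\ref{lem:ring}, we may restrict to $\pi\in\Dih_k$ at a further cost $\lesssim v^4$. By \eqref{eq:dih} and Proposition~\ref{prop:free}, what remains is the sum of the first $p+1$ terms of $\sV(F,F')$. The other terms total $\lesssim v^4$, again by Proposition~\ref{prop:free}.
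\end{proof}

\subsection{Gaussian approximation: Proof of Theorem~\ref{thm:main}}

We use three standard inequalities. First, $\|(\bU\bU^\top)^{1/2}-(\bV\bV^\top)^{1/2}\|_F\le\sqrt2\|\bU-\bV\|_F$ \cite{AY}. Second, replacing two laws by the Gaussians with the same means and covariances does not increase $\Wass$ \cite{Gel}. Third, by the Powers--St\o rmer inequality \cite{PS},
\begin{equation}\label{eq:PS}
\Wass\big(\sN(\bm0,\bS),\sN(\bm0,\bS')\big)^2\le\|\bS^{1/2}-\bS'^{\,1/2}\|_F^2\le\|\bS-\bS'\|_*.
\end{equation}

\begin{lemma}\label{lem:hess}
Let $\bm F:\RR^n\to\RR^r$ be $C^2$, with $\|\nabla^2F_j\|\le\varepsilon$ everywhere for each $j$. Then $\Wass\big(\bm F(g)-\EE\bm F(g),\sN(\bm0,\Cov\bm F(g))\big)\le2r^{3/2}\varepsilon$.
\end{lemma}

\begin{proof}
Let $b_t$ be a Brownian motion in $\RR^n$, and let $\bU_t:=\EE[\nabla\bm F(b_1)\mid b_t]\in\RR^{r\times n}$ and $\bH_t:=(\bU_t\bU_t^\top)^{1/2}$. By It\^o's formula and martingale representation,
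\[
\bm F(b_1)-\EE\bm F(b_1)=\int_0^1\bU_t\,db_t=\int_0^1\bH_t\,d\beta_t
\]
for a Brownian motion $\beta_t$ in $\RR^r$ on an enlarged probability space. Each row of $\bU_t$ is an $\varepsilon$-Lipschitz function of $b_t$, so each entry of $\bH_t$ is $\sqrt{2r}\,\varepsilon$-Lipschitz. The Poincar\'e inequality gives $\EE\|\bH_t-\EE\bH_t\|_F^2\le2r^3\varepsilon^2t$. By the It\^o isometry, the Gaussian vector $\int_0^1\EE[\bH_t]\,d\beta_t$ is within $r^{3/2}\varepsilon$ of $\bm F(b_1)-\EE\bm F(b_1)$ in $L^2$. By the second inequality above, its law is also within $r^{3/2}\varepsilon$ of $\sN(\bm0,\Cov\bm F(g))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both $F_j$ and the tensors $c_{F_j}^{(k)}$ are integrals against $\mu_{f_j}$ of their resolvent counterparts. Apply Proposition~\ref{prop:cov} with $\eta=\min\{|\im z|,|\im z'|\}$, note that $\eta^{-C}\le|\im z|^{-C}|\im z'|^{-C}$, and integrate. For $s$ large enough, \eqref{eq:HS} gives Part 1. Part 3 follows in the same way from Proposition~\ref{prop:gauss}.

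The second derivative of $\Tr(\bB\bG(z))$ in a unit direction $\bh\in\RR^n$ is $2\Tr(\bB\bG\bH\bG\bH\bG)$, where $\bH=\sum_ih_i\bA_i$. By \eqref{eq:v}, this is at most $2v^2|\im z|^{-3}$ in modulus. Hence $\|\nabla^2F_j\|\le Cv^2$. Part 2 now follows from Lemma~\ref{lem:hess}, Part 1, and \eqref{eq:PS}.
\end{proof}

\subsection{Determinantal formula: Proof of Proposition~\ref{prop:det}}

\begin{proof}[Proof of Proposition~\ref{prop:det}]
Write $\bM_t=\bM(z;t\bB)$ and $\bM'_{t'}=\bM(z';t'\bB')$. The map $\bS\mapsto\bU\bS\bV$ has trace $\Tr(\bU)\Tr(\bV)$. Transposing the second factor, we get
\[
\Tr\sK^k=\sum_{\bi\in[n]^k}\Tr(\bM_t\bA_{i_1}\cdots\bM_t\bA_{i_k})\Tr(\bM'_{t'}\bA_{i_1}\cdots\bM'_{t'}\bA_{i_k}).
\]
By Lemma~\ref{lem:decay}, this sum and its derivatives of order at most one in each of $t,t'$ are $O(k^2\rho^{2k})$, uniformly in $t,t'$. So $\sK$ has spectral radius less than one, and series in $\Tr\sK^k$ may be differentiated termwise. By Proposition~\ref{prop:free}, $\partial_t\partial_{t'}\Tr\sK^k=(c_F^{(k)},c_{F'}^{(k)})$ at $t=t'=0$. Finally,
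\[
\sum_{k\ge1}\frac{w_k}k\Tr\sK^k=-2\log\det(1-\sK)-\Tr\sK-\tfrac12\Tr\sK^2.\qedhere
\]
\end{proof}

\section{Applications to spiked matrix models}

\subsection{General noise: Proof of Theorem~\ref{thm:outlier}}\label{sec:outlier}

\begin{proof}[Proof of Theorem~\ref{thm:outlier}]
Constants here depend on $\delta$ and $r$. We may assume $v\le1$, since otherwise both random vectors have $L^2$ norm $O(v)$. We have $\spec(\fX)\subseteq[-3/\delta,\lambda-\delta]$. Also $\lambda\le\lambda_{\max}(\fX)+\theta$, because $m_{\bu}(\lambda)=1/\theta$. On $I:=[\lambda-\delta/4,\lambda+\delta/4]$, the functions $m_{\bx}$ have bounded derivatives of each order for unit $\bx$, and $-m_{\bu}'\ge m_{\bu}^2\ge c>0$.

Choose a smooth cutoff $\chi$ that equals one on $J:=[-5/\delta,\lambda-3\delta/4]$ and is supported in $(-6/\delta,\lambda-\delta/2)$. For $z\in I$, set
\[
f_z(t):=\frac{\chi(t)}{z-t},\qquad\Delta_{\bx}(z):=\langle\bx,f_z(\bX)\bu\rangle-m_{\bx}(z).
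\]
Let $\bx$ range over $\bu,\bx_1,\dots,\bx_r$. For $l\le3$, the variable $\Delta_{\bx}^{(l)}(z)$ has mean $O(v^2)$ by Theorem~\ref{thm:main}. It is an $O(v)$-Lipschitz function of $g$ by \eqref{eq:HS} and \eqref{eq:v}, so its $L^8$ norm is $O(v)$. Integrating in $z$, we find that
\[
\Xi:=\max_{\bx}\max_{l\le2}\sup_{z\in I}|\Delta_{\bx}^{(l)}(z)|\qquad\text{satisfies}\qquad\|\Xi\|_{L^8}\le Cv.
\]
The extreme eigenvalues of $\bX$ are $v$-Lipschitz in $g$, so $\spec(\bX)\subseteq J$ except with probability $2e^{-c/v^2}$. Hence, for a small constant $c_0$, the event $\mathcal G:=\{\spec(\bX)\subseteq J,\ \Xi\le c_0\}$ fails with probability $O(v^8)$.

On $\mathcal G$, we have $\langle\bx,\bG(z)\bu\rangle=m_{\bx}(z)+\Delta_{\bx}(z)$ for $z\in I$. The equation $\langle\bu,\bG(z)\bu\rangle=1/\theta$ therefore has a root in $I$ within $C\Xi$ of $\lambda$. This root is an eigenvalue of $\bX_\theta$ with eigenvector $\bG(z)\bu$. By interlacing, all other eigenvalues are at most $\lambda_{\max}(\bX)$. So the root is $\hl$, it exceeds the other eigenvalues by at least $\delta/2$, and
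\begin{equation}\label{eq:evec}
\langle\bx,\hu\rangle=\frac{\langle\bx,\bG(\hl)\bu\rangle}{\sqrt{-\langle\bu,\bG'(\hl)\bu\rangle}}.
\end{equation}

Taylor expansion gives $\hl=\lambda+\Delta_{\bu}(\lambda)/a+O(\Xi^2)$. Substituting this into \eqref{eq:evec} shows that $\langle\bx,\hu\rangle$ equals \eqref{eq:xi}, with $\Delta_{\bx}(\lambda)$, $\Delta_{\bu}(\lambda)$, $\Delta_{\bu}'(\lambda)$ in place of $\gamma_{\bx}$, $\gamma_{\bu}$, $\dot\gamma$, up to an error $O(\Xi^2)$. These errors are $O(v^2)$ in $L^2$ on $\mathcal G$. All variables involved are bounded in $L^4$, so by H\"older's inequality the complement of $\mathcal G$ also contributes $O(v^2)$. Finally, Parts 2 and 3 of Theorem~\ref{thm:main} replace the $\Delta$'s by the $\gamma$'s at a cost of $O(v^2)$ in $\Wass$.
\end{proof}

\subsection{Isotropic noise: Proof of Theorem~\ref{thm:iso}}

For real unit vectors $\by,\by'$, write $\bm\Theta_k(\by,\by'):=\sum_{\bi\in[n]^k}\bA_{\bi}\by\by'^\top\bA_{\bi}$. The time-reversed term in \eqref{eq:Gamma} is $\bm\Theta_k(\bu,\bu)$. By \eqref{eq:v} and \eqref{eq:sigma},
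\begin{equation}\label{eq:words}
\sum_{\bi\in[n]^k}|\Tr(\bY\bA_{\bi})|^2\le v^2\|\bY\|_F^2\qquad(k\ge1).
\end{equation}

\begin{lemma}\label{lem:theta}
We have $\|\bm\Theta_k(\by,\by')\|\le v^2$ for $k\ge1$, and $\|\bm\Theta_k(\by,\by')\|_*\le v^2$ for $k\ge2$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:words} and Cauchy--Schwarz. For the second, write $\bA_{\bi}=\bA_\alpha\bA_{\bj}\bA_\beta$ with $\bj\in[n]^{k-2}$. For any matrix $\bN$,
\[
\Tr\big(\bN\bm\Theta_k(\by,\by')\big)=\sum_{\bj,\alpha,\beta}\big\langle\bA_\beta(\bA_{\bj}^\top\bA_\alpha\by'),\ \bN\bA_\alpha(\bA_{\bj}\bA_\beta\by)\big\rangle.
\]
This is at most $v^2\|\bN\|$ in modulus, by Lemma~\ref{lem:cross} with $\sH=\CC^{[n]^{k-2}}$ and \eqref{eq:sigma}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Constants here depend on $\theta$ and $r$. The operator $\fL$ is an isometry, so $\spec(\fX)\subseteq[-2,2]$ and $\bM(z)=m(z)\bI$, where $m+m^{-1}=z$ and $|m|<1$. By Theorem~\ref{thm:first}, if $c(\theta)$ is small then Theorem~\ref{thm:outlier} applies with $\lambda=\theta+\theta^{-1}$. At this point,
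\begin{equation}\label{eq:m}
m=\theta^{-1},\qquad a=-m'=\frac{m^2}{1-m^2},\qquad m''=\frac{2ma}{(1-m^2)^2}.
\end{equation}
It remains to simplify the Gaussian variables in \eqref{eq:xi}.

\emph{Step 1: the kernels.} For a unit vector $\bx$, let $\bB=\frac12(\bx\bu^\top+\bu\bx^\top)$ and $b_{k,\bx}(\bi):=\Tr(\bB\bA_{\bi})$. By continuity, the identity in Proposition~\ref{prop:free} holds for real $z>2$, and it may be differentiated in $z$. By \eqref{eq:D},
\[
\tB=m^2\bB+m^4(1-m^2\Phi)^{-1}\Phi(\bB).
\]
We have $\|\Phi(\bB)\|_F\le v$. Indeed, $\Phi(\bx\bu^\top)$ is the product of the matrix with columns $\bA_i\bx$, which has operator norm at most $v$, and the matrix with rows $\bu^\top\bA_i$, which has Frobenius norm one. So \eqref{eq:words} gives, in $\ell^2$ at $z=\lambda$,
\[
t_k=m^{k+1}b_{k,\bx}+O(v^2m^k),\qquad\partial_zt_k=(k+1)m^km'\,b_{k,\bx}+O(v^2km^k).
\]
Let $\omega_k$ be independent standard Gaussian tensors indexed by $[n]^k$. We realize the variable associated with a statistic $F$ as $\sum_k\sqrt{w_k/k}\,(c_F^{(k)},\omega_k)$, and we put $H_k(\bx):=\sqrt{w_k/k}\sum_{\pi\in\Cyc_k}(b_{k,\bx}^\pi,\omega_k)$. Then, up to $O(v^2)$ in $L^2$,
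\begin{equation}\label{eq:gam}
\gamma_{\bx}=\sum_{k\ge1}m^{k+1}H_k(\bx),\qquad\dot\gamma=-a\sum_{k\ge1}(k+1)m^kH_k(\bu).
\end{equation}

\emph{Step 2: the covariance of $H_k$.} By \eqref{eq:dih}, $\EE H_k(\bx)H_k(\by)=\sum_{\pi\in\Dih_k}(b_{k,\bx}^\pi,b_{k,\by})$. For $k=1$, this is $\bx^\top\bm\Gamma_1\by$. For $k\ge2$, the identity and the reversal each contribute
\[
(b_{k,\bx},b_{k,\by})=\frac12\sum_{\bi}(\bx^\top\bA_{\bi}\bu)(\by^\top\bA_{\bi}\bu+\bu^\top\bA_{\bi}\by)=\frac12\bx^\top\bm\Gamma_k\by.
\]
This also shows that $\bm\Gamma_k\succeq\bm0$ and, by \eqref{eq:words}, that $\|\bm\Gamma_k\|\le2v^2$.

Other terms occur only for $k\ge3$. By reversal invariance, each equals the term of a nontrivial cyclic shift. It is therefore an average of four expressions
\[
\sum_{\bi\in[n]^l,\ \bj\in[n]^{k-l}}(\by_2^\top\bA_{\bi}\bA_{\bj}\by_3)(\by_4^\top\bA_{\bj}\bA_{\bi}\by_1)=\Tr\big(\bm\Theta_l(\by_1,\by_2)\,\bm\Theta_{k-l}(\by_3,\by_4)\big),
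\]
with $1\le l\le k-1$ and unit vectors $\by_1,\dots,\by_4$. One of $l$ and $k-l$ is at least two, so Lemma~\ref{lem:theta} bounds each expression by $v^4$. Thus $\EE H_k(\bx)H_k(\by)=\bx^\top\bm\Gamma_k\by+O(kv^4)$.

\emph{Step 3: conclusion.} By \eqref{eq:PS}, on the span of $\bu$ and the rows of $\bR$, we may couple $H_k(\cdot)$ with $\langle\cdot,\bh_k\rangle$ to within $O(\sqrt k\,v^2)$ in $L^2$, independently over $k$. Substitute \eqref{eq:m} and \eqref{eq:gam} into \eqref{eq:xi}, which is linear in $\bx$. Up to $O(v^2)$, for $\bx\perp\bu$ we get $\xi_{\bx}=\sqrt{1-m^2}\sum_km^k\langle\bx,\bh_k\rangle$. For $\bx=\bu$, the second and third terms of \eqref{eq:xi} cancel, leaving
\[
\xi_{\bu}=\sqrt{1-m^2}\Big(1+\sum_{k\ge1}m^k\Big(\frac1{1-m^2}-\frac{k+1}2\Big)\langle\bu,\bh_k\rangle\Big).
\]
Also $\gamma_{\bu}/a=(m^{-1}-m)\sum_km^k\langle\bu,\bh_k\rangle$. These are the stated formulas.
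\end{proof}

\subsection{A non-Gaussian limit: Proof of Theorem~\ref{thm:sharp}}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $\ell=\lfloor\sqrt d\rfloor$. Partition $[d]$ into a single index $o$ and sets $I_1,I_2,I_3$ with $|I_1|=|I_2|=\ell$. On these three sets, place independent GOE blocks $\bW_1,\bW_2,\bW_3$, scaled so that $\EE\bW_1^2=\EE\bW_2^2=(1-\frac1{2\ell})\bI$ and $\EE\bW_3^2=\bI$. For $j=1,2$, join $o$ to $I_j$ by an independent vector $\bw_j\sim\sN(\bm0,\bI/(2\ell))$. Set all other entries to zero. This noise is isotropic, with $v^2\asymp1/\ell$. Take $\bu$ supported on $I_1$ and $\bx$ supported on $I_2$.

With $\bG_j(z)=(z-\bW_j)^{-1}$, the Schur complement formula gives
\[
\langle\bx,\bG(z)\bu\rangle=G_{oo}(z)\,\langle\bw_1,\bG_1(z)\bu\rangle\,\langle\bw_2,\bG_2(z)\bx\rangle.
\]
Let $\lambda=\theta+\theta^{-1}$ and $a=(\theta^2-1)^{-1}$. The estimates of Section~\ref{sec:outlier} show that, in probability, $\hl\to\lambda$, $G_{oo}(\hl)\to\theta^{-1}$, and $-\langle\bu,\bG'(\hl)\bu\rangle\to a$. Likewise, $\|\bG_1(\lambda)\bu\|^2$ and $\|\bG_2(\lambda)\bx\|^2$ tend to $a$.

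Condition on $\bW_1,\bW_2$. The last two factors above, multiplied by $\sqrt{2\ell}$, are then independent Gaussian analytic functions of $z$. With probability tending to one, their variances are bounded on a fixed complex disc around $\lambda$. By Cauchy's formula their derivatives are tight near $\lambda$, so evaluating them at $\hl$ instead of $\lambda$ changes them by $o(1)$ in probability. At $\lambda$, they converge jointly to $\sqrt a\,\xi_1$ and $\sqrt a\,\xi_2$. By \eqref{eq:evec}, $2\ell\langle\bx,\hu\rangle$ converges in law to $\theta^{-1}\sqrt a\,\xi_1\xi_2$, as claimed.

This limit is not Gaussian, and the set of Gaussian laws is weakly closed. So, for large $d$, the variable $\langle\bx,\hu\rangle$ is at $\Wass$ distance at least $c/\ell\asymp v^2$ from every Gaussian law. The same argument applies to $\langle\bx,f_\lambda(\bW)\bu\rangle$, with $f_\lambda$ as in Section~\ref{sec:outlier}.
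\end{proof}

\section{The dual optimizer and the leading eigenvector}

\subsection{Counterexample: Proof of Theorem~\ref{thm:counter}}\label{sec:counter}

We recall what we need from \cite[Theorem 1.9, Lemma 4.4, and Definition 7.8]{Kun}, for isotropic noise and mean $\theta\bu\bu^\top$. The infimum $\Lambda$ in \eqref{eq:lehner} is attained at some $\bZ\succ\bm0$, and every dual optimizer satisfies
\begin{equation}\label{eq:slack}
\bS=\bZ\Phi(\bS)\bZ,\qquad\bS\succeq\bm0,\qquad\Tr\bS=1.
\end{equation}
If $\bS\succ\bm0$, then $\bZ$ is the matrix geometric mean of $\bS$ and $\Phi(\bS)^{-1}$, and
\begin{equation}\label{eq:slack2}
\bZ^{-1}=\Lambda\bI-\theta\bu\bu^\top-\Phi(\bZ).
\end{equation}
The certificate $\bS^{\est}$ is a solution of \eqref{eq:slack} with $\bZ=\alpha\bu\bu^\top+\theta^{-1}\bQ$ for a particular $\alpha>0$. Finally, $\Lambda\to\theta+\theta^{-1}$ when $\theta>1$ and $v\to0$ \cite[Theorem 2.7]{BCSvH}.

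\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $\bJ=\mathsf{Diag}(\bm\epsilon)$ and $d'=d+1+\kappa$. Then $\bJ\bu=\bx$, $\bJ\bx=\bu$, and
\begin{equation}\label{eq:Phi}
\Phi(\bS)=\frac1{d'}\Big(\Tr(\bS)\bI+\kappa\Tr(\bJ\bS)\bJ+\bS^\top+\kappa\bJ\bS^\top\bJ\Big).
\end{equation}
In particular, $\Phi(\bI)=\bI$ and $\Phi(\bJ)=(\kappa+O(1/d))\bJ$. Also $v^2=2(1+\kappa)/d'\le4/d$.

\emph{The true variance.} From \eqref{eq:Phi},
\[
\Phi(\bu\bu^\top)=\frac{\bI+\bu\bu^\top+\kappa\bx\bx^\top}{d'},\qquad\Phi(\bu\bx^\top)=\frac{\kappa\bJ+\bx\bu^\top+\kappa\bu\bx^\top}{d'}.
\]
The map $\Phi$ contracts the operator norm, and $\|\Phi(\bY)\|\le v^2\|\bY\|_*$ for real $\bY$ by Lemma~\ref{lem:theta}. So, for each fixed $k\ge2$, we have in operator norm
\[
\Phi^k(\bu\bu^\top)=\bI/d+O(d^{-2}),\qquad\Phi^k(\bu\bx^\top)=\kappa^k\bJ/d+O(d^{-2}).
\]
Since $\bx^\top\bm\Theta_k(\bu,\bu)\bx=\bx^\top\Phi^k(\bu\bx^\top)\bu$, we get $d\,\bx^\top\bm\Gamma_k\bx\to1+\kappa^k$ for $k\ge2$. The same holds for $k=1$ directly. As $\|\bm\Gamma_k\|\le8/d$, dominated convergence in \eqref{eq:Sigma} gives
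\[
d\,\bx^\top\bm\Sigma\bx\to(1-y)\sum_{k\ge1}y^k(1+\kappa^k)=y+\frac{\kappa y(1-y)}{1-\kappa y}.
\]
Theorem~\ref{thm:iso} then gives the claimed limit of $\sqrt d\,\langle\bx,\hu\rangle$.

\emph{Uniqueness and symmetry.} For $\bS\succeq\bm0$, \eqref{eq:Phi} gives $\Phi(\bS)\succeq\frac{1-\kappa}{d'}\Tr(\bS)\bI$. So, for a given $\bZ\succ\bm0$, every nonzero positive semidefinite fixed point of $\bS\mapsto\bZ\Phi(\bS)\bZ$ is positive definite. Suppose $\bS$ and $\bS'$ both solve \eqref{eq:slack}, and take the largest $t$ with $\bS-t\bS'\succeq\bm0$. Then $\bS-t\bS'$ is a singular fixed point, so it vanishes, and $\bS=\bS'$. Thus $\bS^\star$ and $\bS^{\est}$ are unique and positive definite. (The $\bA_i$ span all symmetric matrices, so the irreducibility conditions imposed on $\bS^{\est}$ in \cite{Kun} hold as well.)

In both cases, it follows that $\bS$ and $\bZ$ commute with all permutations that preserve or swap the two blocks. The spaces $\CC\bu$, $\CC\bx$, and $\{\bu,\bx\}^\perp$ are inequivalent irreducible representations of this group. So $\bS$ and $\bZ$ act on them by scalars $s_u,s_x,s_0$ and $z_u,z_x,z_0$, and $\Tr(\bJ\bS)=\Tr(\bJ\bZ)=0$. Now \eqref{eq:slack} reads $s_u+s_x+(d-2)s_0=1$ and
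\begin{equation}\label{eq:scalar}
d's_u=z_u^2(1+s_u+\kappa s_x),\quad d's_x=z_x^2(1+s_x+\kappa s_u),\quad d's_0=z_0^2\big(1+(1+\kappa)s_0\big).
\end{equation}

\emph{The predicted variance.} We claim that $z_x,z_0\to\theta^{-1}$. For $\bS^{\est}$, this holds by definition. For $\bS^\star$, \eqref{eq:scalar} gives $z_u,z_x\le\sqrt{d'}$ and $z_0\le1+o(1)$. Hence $\Phi(\bZ)=z_0\bI+O(d^{-1/2})$ by \eqref{eq:Phi}. Then \eqref{eq:slack2} shows that both $z_0^{-1}$ and $z_x^{-1}$ equal $\theta+\theta^{-1}-z_0+o(1)$. Since $z_0\le1+o(1)$, the claim follows.

Now \eqref{eq:scalar} gives, in turn, $s_x\to0$, $ds_0\to y$, $s_u\to1-y$, and $ds_x\to y(1+\kappa(1-y))$. Since $s_x=\bx^\top\bS\bx$, this completes the proof.
\end{proof}

\subsection{Nuclear norm approximation: Proof of Proposition~\ref{prop:nuclear}}

The argument adapts the perturbation device used for eigenvector overlaps in \cite{BCSvH}.

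\begin{proof}[Proof of Proposition~\ref{prop:nuclear}]
Let $\varepsilon:=v^{1/2}(\log d)^{3/4}$, which we may assume is small. Let $\bU$ be Hermitian with $\|\bU\|\le1$, let $t>0$, and write $\Lambda(t)$ for the value of \eqref{eq:lehner} with mean $\bA_0+\theta\bu\bu^\top+t\bU$. Using $\bS^\star$ in the dual formula and then Theorem~\ref{thm:first},
\[
t\langle\bU,\bS^\star\rangle\le\Lambda(t)-\Lambda(0)\le\EE\big[\lambda_{\max}(\bX_\theta+t\bU)-\hl\,\big]+C\varepsilon.
\]
On the event $\mathcal G$ of Section~\ref{sec:outlier}, the top spectral gap of $\bX_\theta$ is at least $\delta/2$. A unit vector $\bw$ at angle $\phi$ from $\hu$ then satisfies
\[
\langle\bw,(\bX_\theta+t\bU)\bw\rangle-\hl-t\langle\hu,\bU\hu\rangle\le-\frac\delta2\sin^2\phi+2t|\sin\phi|\le\frac{2t^2}\delta.
\]
Off $\mathcal G$, the left side is at most $2t$. Therefore
\[
\big\langle\bU,\bS^\star-\EE[\hu\hu^\top]\big\rangle\le C\big(t+v^8+\varepsilon/t\big).
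\]
Take $t=\sqrt\varepsilon$ and maximize over $\bU$.
\end{proof}

\begin{thebibliography}{BKNPW26}\small
\bibitem[AY81]{AY} H.~Araki and S.~Yamagami. An inequality for Hilbert--Schmidt norm. \emph{Comm. Math. Phys.} 81, 1981.
\bibitem[AZ06]{AZ} G.~Anderson and O.~Zeitouni. A CLT for a band matrix model. \emph{Probab. Theory Related Fields} 134, 2006.
\bibitem[BBvH23]{BBvH} A.~Bandeira, M.~Boedihardjo, and R.~van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.} 234, 2023.
\bibitem[BCH26]{BCH} B.~Bhattacharya, A.~Chakrabarty, and R.~S.~Hazra. Outlier eigenvalues and eigenvectors of generalized Wigner matrices with finite-rank perturbations. arXiv:2601.10204.
\bibitem[BCSvH24]{BCSvH} A.~Bandeira, G.~Cipolloni, D.~Schr\"oder, and R.~van Handel. Matrix concentration inequalities and free probability II. arXiv:2406.11453.
\bibitem[BKNPW26]{BKNPW} A.~Bandeira, D.~Kunisky, P.~Nizi\'c-Nikolac, L.~Pesenti, and R.~Wang. Matrix concentration and equivalent operators on Fock spaces. arXiv:2610.01982.
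\bibitem[CDM18]{CDM} M.~Capitaine and C.~Donati-Martin. Non universality of fluctuations of outlier eigenvectors for block diagonal deformations of Wigner matrices. arXiv:1807.07773.
\bibitem[CES20]{CES} G.~Cipolloni, L.~Erd\H os, and D.~Schr\"oder. Functional central limit theorems for Wigner matrices. arXiv:2012.13218.
\bibitem[Cha09]{Cha} S.~Chatterjee. Fluctuations of eigenvalues and second order Poincar\'e inequalities. \emph{Probab. Theory Related Fields} 143, 2009.
\bibitem[CK25]{CK} S.~Chen and D.~Kunisky. Universal entrywise eigenvector fluctuations in delocalized spiked matrix models and asymptotics of rounded spectral algorithms. arXiv:2512.11785.
\bibitem[Dav95]{Dav} E.~B.~Davies. The functional calculus. \emph{J. London Math. Soc.} 52, 1995.
\bibitem[DMB17]{DMB} M.~Diaz, J.~Mingo, and S.~Belinschi. On the global fluctuations of block Gaussian matrices. arXiv:1711.07140.
\bibitem[EL26]{EL} L.~Erd\H os and J.~Lee. Mesoscopic eigenvalue statistics for correlated random matrices. arXiv:2607.05848.
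\bibitem[EMZ20]{EMZ} R.~Eldan, D.~Mikulincer, and A.~Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Ann. Probab.} 48, 2020.
\bibitem[Gel90]{Gel} M.~Gelbrich. On a formula for the $L^2$ Wasserstein metric between measures on Euclidean and Hilbert spaces. \emph{Math. Nachr.} 147, 1990.
\bibitem[GLZ24]{GLZ} R.~Geng, D.-Z.~Liu, and G.~Zou. Outliers for deformed inhomogeneous random matrices. arXiv:2407.12182.
\bibitem[HT05]{HT} U.~Haagerup and S.~Thorbj\o rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group. \emph{Ann. of Math.} 162, 2005.
\bibitem[Jan97]{Jan} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.
\bibitem[KN23]{KN} T.~Kr\"uger and Y.~Nemish. Mesoscopic spectral CLT for block correlated random matrices. arXiv:2303.17020.
\bibitem[Kun26]{Kun} D.~Kunisky. Lehner's operator norm formulas, semidefinite programming, and spiked matrix models. arXiv:2606.14687.
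\bibitem[Leh99]{Leh} F.~Lehner. Computing norms of free operators with matrix coefficients. \emph{Amer. J. Math.} 121, 1999.
\bibitem[MS06]{MS} J.~Mingo and R.~Speicher. Second order freeness and fluctuations of random matrices I. \emph{J. Funct. Anal.} 235, 2006.
\bibitem[PRS11]{PRS} A.~Pizzo, D.~Renfrew, and A.~Soshnikov. Fluctuations of matrix entries of regular functions of Wigner matrices. arXiv:1103.1170.
\bibitem[PS70]{PS} R.~Powers and E.~St\o rmer. Free states of the canonical anticommutation relations. \emph{Comm. Math. Phys.} 16, 1970.
\end{thebibliography}

\end{document}
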